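\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Tm}{Theorem}[section]
\newtheorem{La}[Tm]{Lemma}
\newtheorem{Pn}[Tm]{Proposition}
\newtheorem{Rk}[Tm]{Remark}
\newtheorem{Nn}[Tm]{Notation}
\def\om{\omega}
\def\G{\Gamma}
\def\wh{\widehat}
\def\ov{\overline}
\def\clr{\mathcal R}
\def\clo{\mathcal O}
\def\cla{\mathcal A}
\def\BZ{\mathbb Z}
\def\sO{\widetilde O}
\def\col{\mathrm{col}}
\def\rk{\mathrm{rank}\,}

\title{Determinants and characteristic polynomials at the cost of matrix multiplication: computation without divisions and bit complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Over a field, determinants and characteristic polynomials cost no more than matrix multiplication, that is, $O(n^\om)$ operations. We prove the same bound without divisions, over any commutative ring and in depth $O(\log^3 n)$. We also reach the exponent $\om$ in the bit complexity of the characteristic polynomial (by a Monte Carlo algorithm) and of the determinant (deterministically), and for determinants of matrix polynomials in two variables.
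\end{abstract}

\section{Introduction}

The characteristic polynomial of an $n\times n$ matrix $A$ over a commutative ring $R$ will be written in the reversed form
\begin{equation}\label{I1}
\chi_A(x)=\det(I-xA).
\end{equation}
Its coefficient at $x^n$ equals $(-1)^n\det A$. We compare the cost of computing $\chi_A$ with the cost $O(n^\om)$ of a matrix product. Here $\om$ $(2<\om\le3)$ is the exponent of any fixed recursive bilinear multiplication scheme.

Over a field, $O(n^\om)$ operations suffice for $\det A$ \cite{St69,BH} and for $\chi_A$ \cite{NP} (see \cite{KG} for a bound with an extra logarithm). These algorithms use divisions. Without divisions, the classical methods of V.~Strassen \cite{St73} and S.J.~Berkowitz \cite{Be} lose a factor of about $n$. This loss was reduced by E.~Kaltofen \cite{Ka} and then by E.~Kaltofen and G.~Villard \cite{KV}, who obtained the exponent $3.2$ for $\om=3$ and the exponent $2.698$ for $\om=2.376$. Faster multiplication, including the bound $9/4$ over $\mathbb C$ announced in \cite{OAI}, lowers their exponent but does not bring it down to $\om$. There is a similar gap in polylogarithmic depth. Deterministic algorithms use about $n^{\om+1/2}$ operations \cite{PS} or slightly fewer \cite{GP}, and the exponent $\om$ was reached in \cite{KP} with random choices and divisions.

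The gap appears again when the growth of the entries is taken into account. Up to logarithmic factors, the determinant of a matrix polynomial of degree $d$ in one variable costs $n^\om d$ field operations \cite{Sto03,LNZ}. The determinant of a matrix with $b$-bit integer entries costs $n^\om b$ bit operations by the Las Vegas algorithm of A.~Storjohann \cite{Sto05}. For the characteristic polynomials of such matrices, the best bounds known to us are those of \cite{KV}. To our knowledge, it has remained open whether the exponent $\om$ can be attained without divisions, for these characteristic polynomials, or for integer determinants without randomisation. We answer these questions affirmatively (for polynomial entries, in characteristic zero or greater than $2n$).

Our starting point is the work of A.~Sakhnovich \cite{Sa} on Toeplitz-block Toeplitz matrices. Such a matrix satisfies two matrix identities, one for each index. It is shown in \cite{Sa} that the two identities together determine the inverse from far less information than either of them alone. This information is a coupling block in a pencil with two parameters, and the coupling disappears from the resolvent when either parameter tends to infinity. We use both features, and put the input $A$ in the place of the coupling:
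\begin{equation}\label{I2}
G(x,y)=I-(x+y)Z+xyZA,
\end{equation}
where $Z$ is the cyclic shift. The series $\Phi=G^{-1}$ satisfies two identities
\begin{equation}\label{I3}
(I-yZ)\Phi=I+xZ(I-yA)\Phi,\qquad (I-xZ)\Phi=I+yZ(I-xA)\Phi.
\end{equation}

Consider the coefficients at $x^iy^j$ of a suitable $m\times m$ submatrix of $\Phi$, and put $k=n/m$. The first identity yields a recurrence of order $k$ in $i$, and the second yields a recurrence of order $k$ in $j$. In order to reach $j=n$ with the first recurrence alone, we would have to know a strip of about $2mn^2$ entries. With both recurrences, the corner $i,j<2k$ suffices, and it has only $4n^2$ entries. We repeatedly double the side of this corner and halve $m$. No divisions occur, because $G(x,0)$ and $G(0,y)$ do not depend on $A$.

Several ingredients come from earlier work. Projections of the resolvent are due to D.~Wiedemann \cite{Wi} and D.~Coppersmith \cite{Co}. Expansion around a fixed matrix for which all the divisors are units is used in \cite{St73,Ka,KV}. In \cite{KV}, the block size is fixed, and the projected sequence is computed from $A$ by baby steps and giant steps. Here it is computed from the shorter sequence with blocks twice as large. Halving one parameter while doubling another is familiar from \cite{KG,GJV,Sto03} and, for series in two variables, from \cite{KL}.

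In Section \ref{S2} we prove the main Theorem \ref{TmMain} on computation without divisions. Section \ref{S3} treats matrix polynomials in two variables (Theorem \ref{TmPol}) and integer matrices (Theorems \ref{TmInt} and \ref{TmDet}). Two lemmas needed for matrices with repeated eigenvalues are proved in the Appendix.

\begin{Nn}\label{Nn1}
The standard basis is $e_0,\ldots,e_{n-1}$, and $Ze_j=e_{j+1}$ with indices modulo $n$. For $n=mk$ we put $J_m=\begin{bmatrix}e_0&e_k&\ldots&e_{(m-1)k}\end{bmatrix}$.
\end{Nn}

The transpose of $V$ is $V^\tau$, and $\col$ denotes a block column. The coefficient at $x^i$ of a series $S$ is $S_i$. The symbol $\sO$ hides powers of the logarithms of the size parameters. The constants of the multiplication scheme belong to the ground ring, and they are integers when we count bit operations. A Monte Carlo algorithm returns the correct answer with probability at least $2/3$ on every input.

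\section{Computation without divisions}\label{S2}

\paragraph{1.} Let $\clr$ be a commutative ring. We call $S\in\clr[[x]]^{m\times m}$ \emph{$k$-rational} over $\clr$ if there are matrix polynomials $D$ and $\wh D$ of degree at most $k$ such that $D(0)=\wh D(0)=I$ and both $SD$ and $\wh DS$ are polynomials of degree less than $k$. The coefficients of $SD$ at $x^k,\ldots,x^{2k-1}$ vanish exactly when
\begin{equation}\label{T1}
T\,\col\begin{bmatrix}D_1&\ldots&D_k\end{bmatrix}
=-\col\begin{bmatrix}S_k&\ldots&S_{2k-1}\end{bmatrix},
\quad T:=\{S_{k-1+i-j}\}_{i,j=1}^k .
\end{equation}
The usual uniqueness argument for Pad\'e approximants works over any $\clr$.

\begin{La}\label{LaU}
Let $S$ be $k$-rational, and let $D=I+\sum_{j=1}^kD_jx^j$ be formed from any solution of \eqref{T1}. Then $S=ND^{-1}$, where $N=SD \bmod x^k$.
\end{La}

\begin{proof}
By \eqref{T1}, the series $SD-N$ is divisible by $x^{2k}$. Hence so is
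$$\wh D(SD-N)=(\wh DS)D-\wh DN.$$
The right-hand side is a polynomial of degree less than $2k$, and therefore it vanishes. It remains to note that $\wh D$ is invertible as a series.
\end{proof}

\paragraph{2.} We solve \eqref{T1} by recovering $T^{-1}$ from a matrix identity, as in \cite{KKM,Sa}. The use of Newton's iteration on the factors in such an identity goes back to V.~Pan \cite{Pan}.

\begin{Pn}\label{PnC}
Let $\pi\in\clr$ satisfy $\pi^h=0$. Let $S$ be $k$-rational, and let $T$ be congruent modulo $\pi$ to a given permutation matrix $T_0$.

Then \eqref{T1} has a unique solution. This solution and $S\bmod x^{4k}$ are obtained from $S\bmod x^{2k}$ by $O(\log(2kh))$ additions, subtractions and multiplications of matrix polynomials over $\clr$ of size $O(m)$ and degree $O(k)$.
\end{Pn}

\begin{proof}
Since $\pi$ is nilpotent, $T$ is invertible. Let $\cla_0$ be the $k\times k$ block matrix with $I_m$ on the subdiagonal and zeros elsewhere. Let $\cla_1$ be obtained from $\cla_0$ by placing $I_m$ in the upper right corner. Since $T$ is block Toeplitz, $\cla_1T-T\cla_0$ vanishes outside its first block row and its last block column. Thus
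\begin{equation}\label{T2}
\cla_1T-T\cla_0=\Pi\wh\Pi,
\end{equation}
where $\Pi$ has $2m$ columns, $\wh\Pi$ has $2m$ rows, and both are read off from that row and that column. Put $\G=T^{-1}\Pi$ and $\wh\G=\wh\Pi T^{-1}$. Then \eqref{T2} gives $T^{-1}=\cla_0T^{-1}\cla_1^{-1}+\G\wh\G\cla_1^{-1}$. We iterate this relation and use $\cla_0^k=0$:
\begin{equation}\label{T3}
T^{-1}=\begin{bmatrix}\G&\cla_0\G&\ldots&\cla_0^{k-1}\G\end{bmatrix}
\col\begin{bmatrix}\wh\G\cla_1^{-1}&\ldots&\wh\G\cla_1^{-k}\end{bmatrix}.
\end{equation}
Both factors in \eqref{T3} are block Toeplitz. Applying either of them, or $T$, to a block column or a block row amounts to one product of matrix polynomials of the stated size.

Suppose that $\G'\equiv\G$ and $\wh\G'\equiv\wh\G$ modulo $\pi^r$. For $r=1$ we may take $T_0^{-1}\Pi$ and $\wh\Pi T_0^{-1}$. Let $W$ be the right-hand side of \eqref{T3} formed from $\G'$ and $\wh\G'$ and kept in factored form. Then $W\equiv T^{-1}$ modulo $\pi^r$. Set
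$$\G''=\G'+W(\Pi-T\G'),\qquad \wh\G''=\wh\G'+(\wh\Pi-\wh\G'T)W .$$
The differences
$$\G''-\G=(I-WT)(\G'-\G),\qquad \wh\G''-\wh\G=(\wh\G'-\wh\G)(I-TW)$$
are divisible by $\pi^{2r}$. After $\lceil\log_2h\rceil$ steps we know $\G$ and $\wh\G$, and \eqref{T3} gives $D$.

Finally, the iteration $X\mapsto X(2I-DX)$, started at $X=I$, gives $D^{-1}\bmod x^{4k}$ in $O(\log(2k))$ steps. Lemma \ref{LaU} then gives $S\bmod x^{4k}$.
\end{proof}

\paragraph{3.} The cyclic shift supplies series to which Proposition \ref{PnC} applies.

\begin{La}\label{LaZ}
Let $\pi\in\clr$ be nilpotent, let $n=mk$, and let $M\equiv Z$ and $E\equiv I$ modulo $\pi$. Then
\begin{equation}\label{T4}
S=J_m^\tau(I-xM)^{-1}EJ_m
\end{equation}
is $k$-rational, and $T$ is congruent modulo $\pi$ to a permutation matrix depending only on $m$ and $k$. For $m=1$, the solution of \eqref{T1} is $D=\chi_M$.
\end{La}

\begin{proof}
Introduce the $n\times n$ matrices
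$$\wh K=\col\begin{bmatrix}J_m^\tau&J_m^\tau M&\ldots&J_m^\tau M^{k-1}\end{bmatrix},\quad
K=\begin{bmatrix}M^{k-1}EJ_m&\ldots&EJ_m\end{bmatrix}.$$
Every residue modulo $n$ has a unique representation $jk+i$, and a unique representation $jk-i$, with $0\le i<k$ and $0\le j<m$. Therefore $K$ and $\wh K$ are congruent to fixed permutation matrices, and so they are invertible. Since $S_i=J_m^\tau M^iEJ_m$, we have $T=\wh KK$.

By the invertibility of $K$, there are matrices $D_j$ such that
$$M^kEJ_m+\sum_{j=1}^kM^{k-j}EJ_mD_j=0.$$
Multiplying from the left by $J_m^\tau M^i$, we see that the coefficient of $SD$ at $x^{k+i}$ vanishes for every $i\ge0$. The polynomial $\wh D$ is obtained from $\wh K$ in the same way.

For $m=1$, the adjugate formula shows that $S\chi_M$ is a polynomial of degree less than $n$. Hence $\chi_M$ gives a solution of \eqref{T1}, and the solution is unique.
\end{proof}

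\paragraph{4.} We recall the result of D.G.~Cantor and E.~Kaltofen \cite{CK}. Polynomials of degree less than $L$ over any ring, commutative or not, can be multiplied without divisions by $O(L\log^2(2L))$ ring operations, in depth $O(\log(2L))$ and with one layer of multiplications. We apply this to the ring of $m\times m$ matrices over $R$ and use the Kronecker substitution. It follows that two such matrices over $R[x,y]$, of degree $O(k)$ in each variable, are multiplied by
\begin{equation}\label{T5}
O\big(m^\om k^2\log^2(2k)\big)\ \text{operations in depth}\ O(\log(2mk)).
\end{equation}

\begin{Tm}\label{TmMain}
Let $R$ be a commutative ring and let $n\ge2$. All the coefficients of $\chi_A$, and in particular $\det A$, are computed from the entries of $A\in R^{n\times n}$ by a straight-line program with $O(n^\om)$ additions, subtractions and multiplications. The depth of this program is $O(\log^3n)$.
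\end{Tm}

\begin{proof}
Step 1. Bordering $A$ with zeros does not change $\chi_A$, and so we assume that $n$ is a power of $2$. Let $G$ be given by \eqref{I2}. For $m=n,n/2,\ldots,1$ and $k=n/m$, we shall compute
\begin{equation}\label{T6}
S^{(m)}:=J_m^\tau\,G^{-1}J_m\quad\text{modulo }(x^{2k},y^{2k}).
\end{equation}
For $m=n$ this is $I+(x+y)Z+xy(2Z^2-ZA)$.

Put $E(t)=(I-tZ)^{-1}$ and $M(t)=E(t)Z(I-tA)$, so that $E(0)=I$ and $M(0)=Z$. The two identities \eqref{I3} take the form
\begin{equation}\label{T7}
G^{-1}=\big(I-xM(y)\big)^{-1}E(y)=\big(I-yM(x)\big)^{-1}E(x).
\end{equation}
The matrices $E$ and $M$ are used only in the proof and are not computed.

Step 2. Let \eqref{T6} be known for some $m>1$. By the first equality in \eqref{T7}, $S^{(m)}$ is a series in $x$ of the form \eqref{T4} over $\clr=R[y]/(y^{2k})$, with $\pi=y$. We know its first $2k$ coefficients. Lemma \ref{LaZ} and Proposition \ref{PnC} give
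$$S^{(m)}\ \text{modulo }(x^{4k},y^{2k}).$$
By the second equality in \eqref{T7}, $S^{(m)}$ is also a series in $y$ of the form \eqref{T4} over $\clr=R[x]/(x^{4k})$, with $\pi=x$. Its first $2k$ coefficients have just been found. A second application of the same statements gives
$$S^{(m)}\ \text{modulo }(x^{4k},y^{4k}).$$
Since $J_{m/2}$ consists of every other column of $J_m$, a submatrix of the result is \eqref{T6} for $m/2$.

Step 3. For $m=1$ we solve \eqref{T1} over $R[y]/(y^{2n})$ by Proposition \ref{PnC}. According to Lemma \ref{LaZ}, the solution is
$$\det\big(I-xM(y)\big)=(1-y^n)^{-1}\det G(x,y).$$
The degree of $\det G$ in $y$ is at most $n$. Hence multiplication by $1-y^n$ modulo $y^{2n}$ gives $\det G$ exactly. The coefficient of $\det G$ at $x^n$ equals
$$\det\big(-Z(I-yA)\big)=-\chi_A(y).$$

Step 4. The stage with the parameters $m$ and $k$ uses $O(\log(2k))$ products of the kind \eqref{T5}. Since $\om>2$, the total number of operations is bounded by a constant multiple of
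$$\sum_{k=1,2,4,\ldots,n}(n/k)^\om k^2\log^3(2k)
=n^\om\sum_{k=1,2,4,\ldots,n}k^{2-\om}\log^3(2k)=O(n^\om).$$
There are $O(\log n)$ stages, each of depth $O(\log^2n)$. No step involves a division or a test on the entries of $A$.
\end{proof}

\begin{Rk}
With the usual matrix multiplication, the program has size $O(n^3)$. The dependence on $\om$ cannot be improved. Indeed, by \cite{BS}, a division-free program for $\det A$ yields one for all its partial derivatives, that is, for the adjugate of $A$, which is longer by at most a constant factor. The adjugate of
$$\begin{bmatrix}I&X&0\\0&I&Y\\0&0&I\end{bmatrix}$$
contains the block $XY$. The same result of \cite{BS} and Theorem \ref{TmMain} give the adjugate in $O(n^\om)$ operations without divisions.
\end{Rk}

\section{Polynomial and integer matrices}\label{S3}

A direct application of Theorem \ref{TmMain} to polynomial or integer entries would add a third growing parameter, namely the length of the elements of $R$. Instead, we let this length play the role of the second index. We can then no longer prescribe $T$ modulo $\pi$, and $T$ may be singular.

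In this section, $\clo$ is either the localisation of $\mathbb K[y]$ at $\pi=y$, where $\mathbb K$ is a field, or the localisation of $\BZ$ at a prime $\pi=p$. Its field of fractions is $F$, and a bar denotes reduction modulo $\pi$. An \emph{operation} means an operation in $\mathbb K$ in the first case, and $\sO(\log p)$ bit operations in the second.

\begin{La}\label{LaS}
Let $S\in\clo[[x]]^{m\times m}$ be $k$-rational over $F$, and let $\rk\ov T=\rk T$. Then a solution of \eqref{T1} modulo $\pi^h$, as well as $S$ modulo $(x^{4k},\pi^h)$, can be computed from $S$ modulo $(x^{2k},\pi^h)$ in $\sO(m^\om kh)$ operations.
\end{La}

\begin{proof}
The equality of the ranks means that the nonzero Smith invariants of $T$ over $\clo$ are units. Hence a system $TX=B$ with $B$ over $\clo$ is solvable over $\clo$ whenever it is solvable over $F$. The same holds for the system defining $\wh D$, whose matrix is $T$ with the block rows and columns in reverse order. By Lemma \ref{LaU} over $F$ and its transposed version, $S$ is $k$-rational over $\clo$, and therefore over $\clo/(\pi^h)$. As in Proposition \ref{PnC}, it now suffices to find any solution of \eqref{T1} modulo $\pi^h$.

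To solve a solvable system $TX=B$ modulo $\pi^h$, we first find a solution $X'$ modulo $\pi^r$, where $r=\lceil h/2\rceil$. The system $TX''=\pi^{-r}(B-TX')$ is again solvable. We solve it modulo $\pi^{h-r}$ and return $X'+\pi^rX''$. All the products in this recursion cost $\sO(m^\om kh)$ operations. There remain $h$ solvable systems $\ov TX=\ov B$, each with $m$ right-hand sides, over the residue field.

These are solved by means of approximant bases (compare \cite{KN}). Put $X(x)=\sum_{j=1}^kX_jx^{j-1}$ and $B(x)=\sum_{i=1}^k\ov B_ix^{k-2+i}$, where $X_j$ and $\ov B_i$ are the blocks of $X$ and $\ov B$. The system is equivalent to
\begin{equation}\label{S1}
\ov S(x)X(x)-Y(x)-B(x)C\equiv0\pmod{x^{2k-1}}
\end{equation}
with $\deg X\le k-1$, $\deg Y\le k-2$ and $C=I_m$. Consider the module of all polynomial columns $\col\begin{bmatrix}X&Y&C\end{bmatrix}$ satisfying \eqref{S1}, with the shifted degree
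$$\max\{\deg X,\ \deg Y+1,\ \deg C+k-1\}.$$
A basis of this module which is reduced for this degree can be computed in $\sO(m^\om k)$ operations \cite{GJV,JNV}. Being reduced means that the shifted degree of a polynomial combination of the basis columns is the maximum of the shifted degrees of its terms.

Thus, a solution of shifted degree at most $k-1$ involves only basis columns of shifted degree at most $k-1$, and those with $C\ne0$ enter with constant coefficients. Consequently, a constant combination of these columns has $C=I_m$. It is found by linear algebra within the same cost.
\end{proof}

In the next theorem, random elements are drawn from a subset of $\mathbb K$ with $(2nd_1d_2)^c$ elements, where $c$ is a sufficiently large absolute constant. A finite field which is too small is first replaced by an extension of logarithmic degree.

\begin{Tm}\label{TmPol}
Let $P\in\mathbb K[x,y]^{n\times n}$ have degrees at most $d_1$ in $x$ and at most $d_2$ in $y$ $(d_1,d_2\ge1)$. Let the characteristic of $\mathbb K$ be zero or greater than $2nd_1$.

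Then $\det P$ is computed by a Monte Carlo algorithm in $\sO(n^\om d_1d_2)$ operations. In particular, in characteristic zero or greater than $2n$, the characteristic polynomial of a matrix of degree $d\ge1$ over $\mathbb K[y]$ is so computed in $\sO(n^\om d)$ operations.
\end{Tm}

\begin{proof}
Step 1. Bordering $P$ with an identity block, we make $n$ a power of $2$. The characteristic is now zero or greater than $nd_1$. Choose a random point $(a_1,a_2)$. If $P(a_1,a_2)$ is singular, return $0$. Otherwise, replace $P$ by $x^{d_1}y^{d_2}P(a_1+1/x,\,a_2+1/y)$. Its leading coefficients in $x$ and in $y$ are then invertible over $\mathbb K(y)$ and $\mathbb K(x)$, respectively. This change of variables and the translation below are applied to $P$, and undone on $\det P$, in $\sO(n^2d_1d_2)$ operations.

Choose $n\times n$ matrix polynomials $U$ and $V$ with random coefficients and with degrees less than $d_1$ in $x$ and less than $d_2$ in $y$. For $m=n,n/2,\ldots,1$, denote their first $m$ columns by $U_m$ and $V_m$, and put
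$$S^{(m)}=U_m^\tau P^{-1}V_m,\qquad k_1=2nd_1/m,\qquad k_2=2nd_2/m.$$
With high probability, the conclusions of Lemma \ref{LaP} hold for every $m$, both in $x$ over $\mathbb K(y)$ and in $y$ over $\mathbb K(x)$. We assume this from now on.

Step 2. Translate the origin to a new random point $(c_1,c_2)$. We require three conditions.

First, $\det P(c_1,c_2)\ne0$. By Lemma \ref{LaP}, the expansion of $S^{(m)}$ at the new origin is then $k_1$-rational in $x$ over $\mathbb K(y)$ and $k_2$-rational in $y$ over $\mathbb K(x)$.

Second, form the matrices $T$ of \eqref{T1} from the Taylor coefficients of $S^{(m)}$ at a variable point, for every $m$ and for each of the two variables. We require that at $(c_1,c_2)$ they have the same ranks as over $\mathbb K(x,y)$. This implies the rank condition of Lemma \ref{LaS} in both directions.

Third, let $\rho$ be the squarefree part of $\det P$ in $x$, taken primitive over $\mathbb K[y]$, and let $N$ be the numerator of $S^{(1)}$ in lowest terms. We require that the leading coefficient of $\det P$, the discriminant of $\rho$ and the resultant of $N$ and $\rho$, all with respect to $x$, do not vanish at $y=c_2$. The discriminant is not identically zero by the assumption on the characteristic. The resultant is not identically zero by Lemma \ref{LaP}(ii).

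Altogether, we have to avoid the zeros of $O(\log(2n))$ nonzero polynomials of degree $(2nd_1d_2)^{O(1)}$. For large $c$, the total probability of a failure in Steps 1 and 2 is less than $1/3$.

Step 3. For $m=n$, Newton's iteration gives $S^{(n)}$ modulo $(x^{2k_1},y^{2k_2})$ in $\sO(n^\om d_1d_2)$ operations. We proceed as in Step 2 of the proof of Theorem \ref{TmMain}, with Lemma \ref{LaS} in place of Proposition \ref{PnC}. Continuation in $x$ and then in $y$ gives $S^{(m)}$ modulo $(x^{4k_1},y^{4k_2})$, after which we pass to the submatrix $S^{(m/2)}$. Each stage costs
$$\sO(m^\om k_1k_2)=\sO(m^{\om-2}n^2d_1d_2).$$

Compute $\det P(x,0)$ and $\det P(0,y)$ in $\sO(n^\om(d_1+d_2))$ operations by \cite{LNZ}. The third condition of Step 2 allows us to apply Lemma \ref{LaM} to $S^{(1)}$ and $\chi=\det P(x,y)/\det P(0,y)$. We obtain $\chi$ modulo $y^{nd_2+1}$, and multiplication by $\det P(0,y)$ gives $\det P$. The last statement of the theorem is the case $P=I-xA(y)$.
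\end{proof}

For integer matrices, the continuation in the second direction becomes very simple. An integer which is known exactly is known to any $p$-adic precision.

\begin{Tm}\label{TmInt}
Let the entries of $A\in\BZ^{n\times n}$ have at most $b$ bits. Then $\chi_A$ is computed by a Monte Carlo algorithm in $\sO(n^\om b)$ bit operations.
\end{Tm}

\begin{proof}
Border $A$ with zeros so that $n$ is a power of $2$, and put $\beta=b+\log_2(2n)$. Adding $n2^bI$ to $A$, we make $A$ invertible. The corresponding translation of $\det(xI-A)$ is undone in $\sO(n^2\beta)$ bit operations.

Choose $n\times n$ matrices $U$ and $V$ with random integer entries between $1$ and $(2n)^c$, and put
$$S^{(m)}=U_m^\tau(I-xA)^{-1}V_m,\qquad k=2n/m.$$
With high probability, the conclusions of Lemma \ref{LaP} hold for $P=I-xA$ and all $m=n,n/2,\ldots,1$. Then every $S^{(m)}$ is $k$-rational over $\mathbb Q$. The entries of its $i$th coefficient $U_m^\tau A^iV_m$ have $O((i+1)\beta)$ bits.

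The conditions of Lemma \ref{LaS} for all $m$, and those of Lemma \ref{LaM} for $S^{(1)}$ and $\chi_A$, hold for every prime $p>n$ which does not divide one of the following nonzero integers: a largest nonzero minor of each $T$, $\det A$, the discriminant of the squarefree part $\rho$ of $\chi_A$, and the resultant of $\rho$ and the numerator of $S^{(1)}$. By the bounds of Hadamard and Mignotte, their product has $(n\beta)^{O(1)}$ bits. Hence a random prime $p$ between $(n\beta)^{c'}$ and $2(n\beta)^{c'}$ is suitable with high probability, if the constant $c'$ is large.

For $m=n$, compute the first four coefficients directly. Suppose that the first $2k$ coefficients of $S^{(m)}$ are known exactly. Choose $h$ with $h\log p=O(k\beta)$ so that $p^h$ exceeds twice the bound on the entries of the first $4k$ coefficients. Lemma \ref{LaS} gives these coefficients modulo $p^h$, and hence exactly, in
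$$\sO(m^\om k^2\beta)=\sO(m^{\om-2}n^2\beta)$$
bit operations. We then pass to $S^{(m/2)}$.

After the stage $m=1$, we apply Lemma \ref{LaM}. The coefficients of $\chi_A$ have $O(n\beta)$ bits. Thus a precision with $h\log p=O(n\beta)$ determines them, at the cost of $\sO(n^2\beta)$ bit operations.
\end{proof}

For the determinant, the random choices can be removed. We use the following result of S.~Birmpilis, G.~Labahn and A.~Storjohann \cite{BLS} (the computation of a reduced $2$-massager). Given a nonsingular integer matrix $A$ with $b$-bit entries, one can find deterministically, in $\sO(n^\om b)$ bit operations, a permutation matrix $Q$, a diagonal matrix $\Delta$ of powers of $2$ and a unit upper triangular integer matrix $W$ with $|W_{ij}|\le\Delta_{jj}$, such that
\begin{equation}\label{S2e}
A_1=AQW\Delta^{-1}\quad\text{is an integer matrix with odd determinant.}
\end{equation}

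\begin{Tm}\label{TmDet}
Let the entries of $A\in\BZ^{n\times n}$ have at most $b$ bits. Then $\det A$ is computed by a deterministic algorithm in $\sO(n^\om b)$ bit operations.
\end{Tm}

\begin{proof}
Step 1. Border $A$ with an identity block so that $n$ is a power of $2$, and define $\beta$ as above. Run the algorithm of \cite{BLS}, stopping it if it exceeds its time bound. If $A$ is nonsingular, then $\det\Delta$ divides $\det A$ and so does not exceed Hadamard's bound for $A$. When this inequality holds, the columns of $W$ split into $O(n)$ columns with $\beta$-bit entries. Hence we can form $A_1$ and check all the stated properties in $\sO(n^\om b)$ bit operations.

If the time bound, the inequality or one of the checks fails, then $\det A=0$. Otherwise, \eqref{S2e} reduces the problem to $\det A_1$, and the entries of $A_1$ have $O(\beta)$ bits.

Step 2. Factor $A_1^{-1}Z$ over $\BZ/(2)$ into two unit triangular matrices and a permutation matrix \cite{BH}. Lift the three factors to matrices with entries $0$ and $1$, and let $B$ be their product over $\BZ$. Then $\det B=\pm1$ with a known sign. The matrix $M=A_1B$ has entries of $O(\beta)$ bits, and $M\equiv Z$ modulo $2$.

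Lemma \ref{LaZ} applies to $S^{(m)}=J_m^\tau(I-xM)^{-1}J_m$ over every ring $\BZ/(2^h)$, with $k=n/m$ and $\pi=2$. For $m=n$, the first two coefficients are $I$ and $M$. If the first $2k$ coefficients are known exactly, Proposition \ref{PnC} with a suitable $h=O(k\beta)$ gives the first $4k$ coefficients exactly, in $\sO(m^\om k^2\beta)$ bit operations. We then pass to $S^{(m/2)}$. For $m=1$, the same proposition with $h=O(n\beta)$ gives $\chi_M$, and hence $\det M$.
\end{proof}

We do not know whether the random choices can also be removed from Theorems \ref{TmPol} and \ref{TmInt}.

\appendix
\section{Auxiliary results}

The first lemma is a version of G.~Villard's result on generic block projections \cite{Vi} (see also \cite{KV}). The balancing of degrees in its proof is due to H.H.~Rosenbrock \cite{Ro}.

\begin{La}\label{LaP}
Let $F$ be a field, and let $P\in F[x]^{n\times n}$ have degree $d\ge1$ and an invertible leading coefficient. Let $m$ divide $n$, and put $\kappa=nd/m$. Let $U,V\in F[x]^{n\times m}$ have degree less than $d$ and independent coefficients, each uniformly distributed on a set of at least $\sigma$ elements. Put $S=U^\tau P^{-1}V$.

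Then, with probability at least $1-4nd/\sigma$, the following holds.

{\rm(i)} There are $m\times m$ matrix polynomials $D$ and $\wh D$ of degree at most $\kappa$, with determinants dividing $\det P$, such that $SD$ and $\wh DS$ are polynomials of degree less than $2\kappa$. In particular, the expansion of $S$ at any point of $F$ where $\det P\ne0$ is $2\kappa$-rational.

{\rm(ii)} Every root of $\det P$ in the algebraic closure of $F$ is a pole of $S$.
\end{La}

\begin{proof}
The $F[x]$-module $\mathcal X=F[x]^n/PF[x]^n$ has dimension $nd$ over $F$, and its elements are uniquely represented by the columns of degree less than $d$. Let $\nu$ be the largest dimension of a submodule generated by $m$ elements.

Take generators $W=(w_1,\ldots,w_m)$ of such a submodule, and let $H$ be a column reduced basis of the relations between them. The column degrees $k_1,\ldots,k_m$ of $H$ have the sum $\nu$. After a constant change of the generators, the matrix of the leading column coefficients of $H$ equals $I$.

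Suppose that $k_i\ge k_j+2$. Add $x$ times row $j$ to row $i$, which corresponds to another change of the generators. Then subtract from column $i$ a suitable constant multiple of $x^{k_i-k_j-1}$ times column $j$, so as to cancel its term of degree $k_i$. Columns $i$ and $j$ now have degrees at most $k_i-1$ and $k_j+1$, and the other degrees have not increased. Since $\deg\det H=\nu$, these bounds are attained and $H$ is again column reduced. Repeating the procedure, we achieve $k_j\le\lceil\nu/m\rceil\le\kappa$ for all $j$. The relations then show that $W,xW,\ldots,x^{\kappa-1}W$ span the whole submodule.

It follows that some minor of order $\nu$ of the coordinate matrix of $V,xV,\ldots,x^{\kappa-1}V$ is a nonzero polynomial in the coefficients of $V$. Its degree is at most $nd$. By the Schwartz--Zippel lemma, it vanishes with probability at most $nd/\sigma$.

If it does not vanish, then, by the maximality of $\nu$, these vectors span the submodule generated by $V$. In particular, they express $x^\kappa V$, and so the relations between the columns of $V$ are generated by relations of degree at most $\kappa$. Let $D$ be a column reduced basis of these relations. Then $\deg D\le\kappa$. Up to a constant, $\det D$ is the characteristic polynomial of $x$ on a submodule of $\mathcal X$, and so it divides $\det P$. The matrix $P^{-1}VD$ is a polynomial of degree less than $\kappa$. Hence $SD$ is a polynomial of degree less than $\kappa+d\le2\kappa$. The same argument for $P^\tau$ and $U$ gives $\wh D$. The last statement of (i) follows by normalising $D$ and $\wh D$ at the given point.

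Each root $\lambda$ of $\det P$ is a pole of $P^{-1}$. Let $C\ne0$ be the leading Laurent coefficient there. An entry of $U(\lambda)^\tau CV(\lambda)$ is a nonzero quadratic polynomial in the coefficients of $U$ and $V$, and vanishes with probability at most $2/\sigma$. There are at most $nd$ roots, which proves (ii) and the bound on the probability.
\end{proof}

In the second lemma we use the notation of Section \ref{S3}. The recovery of multiplicities from one modular image by Hensel lifting is due to A.~Storjohann (see \cite{KV,DPW}). We use the standard softly linear algorithms for scalar Pad\'e approximation, squarefree decomposition, Hensel lifting of a coprime factorisation and roots of power series \cite{GG}.

\begin{La}\label{LaM}
Let $\chi\in\clo[x]$, $\chi(0)=1$ and $\deg\chi\le k$. Let the residue characteristic be zero or greater than $\deg\chi$, and let $\rho$ be the squarefree part of $\chi$, with $\rho(0)=1$. Let $S=N/\mu\in\clo[[x]]$ be in lowest terms, where $\mu(0)=1$, $\deg N<k$ and $\rho\mid\mu\mid\chi$. Assume that $\deg\ov\chi=\deg\chi$, that $\ov\rho$ is squarefree, and that $\ov N$ and $\ov\rho$ are coprime.

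Then $\chi$ modulo $\pi^h$ can be computed from $\ov\chi$ and from $S$ modulo $(x^{3k},\pi^h)$ in $\sO(kh)$ operations.
\end{La}

\begin{proof}
By Gauss's lemma, every divisor of $\chi$ with constant term $1$ belongs to $\clo[x]$, and its leading coefficient is a unit. The fraction $\ov N/\ov\mu$ is in lowest terms. Hence Pad\'e approximation of $\ov S\bmod x^{2k}$ gives $\ov\mu$ and $e=\deg\mu$. If $e=0$, then $\chi=1$.

Otherwise, consider $S'=\sum_{i\ge0}S_{k+i}x^i$. We have $S'=N'/\mu$, where
$$x^kN'=N-\mu\cdot(S\bmod x^k).$$
Thus $\deg N'<e$, the series $S'$ is $e$-rational, and $\ov{N'}$ is coprime to $\ov\mu$. By Lemma \ref{LaU}, every solution of the system \eqref{T1} of order $e$ for $\ov{S'}$ gives a multiple of $\ov\mu$, that is, $\ov\mu$ itself. The matrix of this system is therefore invertible. Since $k+2e\le3k$, Lemma \ref{LaS} gives $\mu$ modulo $\pi^h$.

Let $\mu=\prod g_j^{\,j}$ and $\chi=\prod f_j^{\,j}$ be the squarefree decompositions over $F$, with $g_j(0)=f_j(0)=1$. Then $\rho=\prod g_j=\prod f_j$. Since $\ov\rho$ is squarefree, these decompositions reduce to the squarefree decompositions of $\ov\mu$ and $\ov\chi$. We can therefore compute all $\ov g_j$ and $\ov f_j$.

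Hensel lifting of the coprime factorisation $\ov\mu=\prod\ov g_j^{\,j}$ gives each $g_j^{\,j}$ modulo $\pi^h$. For $g_j\ne1$ the number $j$ is a unit, and the $j$th root of this series gives $g_j$. Thus we know $\rho$ modulo $\pi^h$. A second lifting, applied to $\ov\rho=\prod\ov f_j$, gives the polynomials $f_j$, and hence $\chi$, modulo $\pi^h$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BS} \textit{W. Baur} and \textit{V. Strassen}, The complexity of partial derivatives, Theoret. Comput. Sci. \textbf{22} (1983), 317--330.

\bibitem{Be} \textit{S.J. Berkowitz}, On computing the determinant in small parallel time using a small number of processors, Inform. Process. Lett. \textbf{18} (1984), 147--150.

\bibitem{BLS} \textit{S. Birmpilis, G. Labahn} and \textit{A. Storjohann}, Deterministic reduction of integer nonsingular linear system solving to matrix multiplication, in: Proc. ISSAC 2019, 58--65.

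\bibitem{BH} \textit{J.R. Bunch} and \textit{J.E. Hopcroft}, Triangular factorization and inversion by fast matrix multiplication, Math. Comp. \textbf{28} (1974), 231--236.

\bibitem{CK} \textit{D.G. Cantor} and \textit{E. Kaltofen}, On fast multiplication of polynomials over arbitrary algebras, Acta Inform. \textbf{28} (1991), 693--701.

\bibitem{Co} \textit{D. Coppersmith}, Solving homogeneous linear equations over $GF(2)$ via block Wiedemann algorithm, Math. Comp. \textbf{62} (1994), 333--350.

\bibitem{DPW} \textit{J.-G. Dumas, C. Pernet} and \textit{Z. Wan}, Efficient computation of the characteristic polynomial, in: Proc. ISSAC 2005, 140--147.

\bibitem{GP} \textit{Z. Galil} and \textit{V. Pan}, Parallel evaluation of the determinant and of the inverse of a matrix, Inform. Process. Lett. \textbf{30} (1989), 41--45.

\bibitem{GG} \textit{J. von zur Gathen} and \textit{J. Gerhard}, Modern computer algebra, third edition, Cambridge University Press, Cambridge 2013.

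\bibitem{GJV} \textit{P. Giorgi, C.-P. Jeannerod} and \textit{G. Villard}, On the complexity of polynomial matrix computations, in: Proc. ISSAC 2003, 135--142.

\bibitem{JNV} \textit{C.-P. Jeannerod, V. Neiger} and \textit{G. Villard}, Fast computation of approximant bases in canonical form, J. Symbolic Comput. \textbf{98} (2020), 192--224.

\bibitem{KKM} \textit{T. Kailath, S.-Y. Kung} and \textit{M. Morf}, Displacement ranks of matrices and linear equations, J. Math. Anal. Appl. \textbf{68} (1979), 395--407.

\bibitem{Ka} \textit{E. Kaltofen}, On computing determinants of matrices without divisions, in: Proc. ISSAC 1992, 342--349.

\bibitem{KP} \textit{E. Kaltofen} and \textit{V. Pan}, Processor efficient parallel solution of linear systems over an abstract field, in: Proc. SPAA 1991, 180--191.

\bibitem{KV} \textit{E. Kaltofen} and \textit{G. Villard}, On the complexity of computing determinants, Comput. Complexity \textbf{13} (2004), 91--130.

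\bibitem{KG} \textit{W. Keller-Gehrig}, Fast algorithms for the characteristic polynomial, Theoret. Comput. Sci. \textbf{36} (1985), 309--317.

\bibitem{KN} \textit{S. Khichane} and \textit{V. Neiger}, Matrices with displacement structure: a deterministic approach for linear systems and nullspace bases, arXiv:2603.02425.

\bibitem{KL} \textit{Y. Kinoshita} and \textit{B. Li}, Power series composition in near-linear time, in: Proc. FOCS 2024.

\bibitem{LNZ} \textit{G. Labahn, V. Neiger} and \textit{W. Zhou}, Fast, deterministic computation of the Hermite normal form and determinant of a polynomial matrix, J. Complexity \textbf{42} (2017), 44--71.

\bibitem{NP} \textit{V. Neiger} and \textit{C. Pernet}, Deterministic computation of the characteristic polynomial in the time of matrix multiplication, J. Complexity \textbf{67} (2021), 101572.

\bibitem{OAI} \textit{OpenAI}, An upper bound of $9/4$ for the matrix multiplication exponent, preprint, 2026, github.com/openai/math.

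\bibitem{Pan} \textit{V. Pan}, Parametrization of Newton's iteration for computations with structured matrices and applications, Comput. Math. Appl. \textbf{24} (1992), no. 3, 61--75.

\bibitem{PS} \textit{F.P. Preparata} and \textit{D.V. Sarwate}, An improved parallel processor bound in fast matrix inversion, Inform. Process. Lett. \textbf{7} (1978), 148--150.

\bibitem{Ro} \textit{H.H. Rosenbrock}, State-space and multivariable theory, Nelson, London 1970.

\bibitem{Sa} \textit{A. Sakhnovich}, Inversion of the Toeplitz-block Toeplitz matrices and the structure of the corresponding inverse matrices, arXiv preprint, 2017.

\bibitem{Sto03} \textit{A. Storjohann}, High-order lifting and integrality certification, J. Symbolic Comput. \textbf{36} (2003), 613--648.

\bibitem{Sto05} \textit{A. Storjohann}, The shifted number system for fast linear algebra on integer matrices, J. Complexity \textbf{21} (2005), 609--650.

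\bibitem{St69} \textit{V. Strassen}, Gaussian elimination is not optimal, Numer. Math. \textbf{13} (1969), 354--356.

\bibitem{St73} \textit{V. Strassen}, Vermeidung von Divisionen, J. Reine Angew. Math. \textbf{264} (1973), 184--202.

\bibitem{Vi} \textit{G. Villard}, Further analysis of Coppersmith's block Wiedemann algorithm for the solution of sparse linear systems, in: Proc. ISSAC 1997, 32--39.

\bibitem{Wi} \textit{D. Wiedemann}, Solving sparse linear equations over finite fields, IEEE Trans. Inform. Theory \textbf{32} (1986), 54--62.

\end{thebibliography}
\end{document}
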